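\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\var}{var}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Generic expanding maps of type III]{The sharp regularity for generic expanding maps of type III}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a closed manifold of any dimension, the generic $C^{1,\omega}$ expanding map preserves no absolutely continuous $\sigma$-finite measure if and only if $\int_0^1\omega(t)^2\log(1/t)\,dt/t=\infty$. In contrast, a suitable random perturbation of any $C^1$ expanding map almost surely preserves a probability equivalent to volume.
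\end{abstract}


\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$, with normalized volume $m$. An \emph{aci$\sigma$} for a non-singular map $f:M\to M$ is a nonzero $f$-invariant $\sigma$-finite measure that is absolutely continuous with respect to $m$. It is an \emph{acip} if it is a probability. Maps with no aci$\sigma$ are said to be of \emph{type III}. For expanding maps, the existence of these measures depends on the regularity of the derivative:
\begin{itemize}
\item there is an acip whenever the derivative is Dini continuous, see Fan and Jiang~\cite{FJ};
\item there are $C^1$ expanding circle maps with no acip, by G\'ora and Schmitt~\cite{GS}, and with no aci$\sigma$, by Bruin and Hawkins~\cite{BH};
\item the absence of an acip is $C^1$-generic, by Quas~\cite{Q} on the circle and by Avila and Bochi~\cite{AB2} in every dimension;
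\item the absence of an aci$\sigma$ is $C^1$-generic on the circle, by Avila and Bochi~\cite{AB1}.
\end{itemize}
Avila and Bochi ask whether the last result holds in higher dimension. It also leaves open the whole range between Dini continuity and bare continuity of the derivative. In that range, Ounesli~\cite{Ou} showed that every modulus of continuity is realized by circle maps which do have an acip.

Here we determine, in every dimension, exactly which moduli of continuity make type III generic.

\smallskip

We turn to the statements. Let $\cE^1$ be the space of $C^1$ expanding maps of $M$, which we assume to be nonempty. A \emph{modulus} is a nonzero continuous concave nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. Embed $M$ in a Euclidean space. For a vector-valued $C^1$ function $F$ on $M$, let
$$
\|F\|_{1,\omega}=\|F\|_{C^1}+[DF]_\omega,\qquad
[DF]_\omega=\sup_{x\ne y}\frac{|DF(x)-DF(y)|}{\omega(\dist(x,y))},
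$$
the supremum being computed in a fixed finite atlas. Let $\cE^{1,\omega}$ be the set of $f\in\cE^1$ of finite norm, with the norm topology. This space is not separable, so we also consider the closure $\cE^{1,\omega}_0\subset\cE^{1,\omega}$ of the set of smooth expanding maps. Both are Baire spaces.

\begin{thm}\label{t.main}
Let $\omega$ be a modulus. If
\begin{equation}\label{e.div}
\int_0^1\omega(t)^2\log\frac1t\,\frac{dt}{t}=\infty,
\end{equation}
then the maps that are exact, conservative and have no aci$\sigma$ form a residual subset of each of $\cE^{1,\omega}$, $\cE^{1,\omega}_0$ and $\cE^1$.

Condition \eqref{e.div} is optimal: if it fails, every map in $\cE^{1,\omega}$ has an acip.
\end{thm}

For instance, if $\omega(t)=(\log\frac1t)^{-1}(\log\log\frac1t)^{-b}$ near $0$, then type III is generic exactly when $b\le1/2$. The Dini condition corresponds to $b>1$.

Smooth maps are not dense in $\cE^{1,\omega}$, so the proof cannot start, as in~\cite{AB1}, by approximating $f$ with a map of bounded distortion. We use instead the following result. Call $f\in\cE^1$ \emph{regular} if there is a probability density $h_f$, positive a.e.\ and in $L^p$ for all $p<\infty$, such that the densities of $f^N_*\mu$ converge to $h_f$ in $L^1$ for every probability $\mu\ll m$. Then $h_fm$ is an exact acip.

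\begin{thm}\label{t.random}
Given $\lambda_0>1$ and $\epsilon>0$, there is a random $C^2$ diffeomorphism $\Psi$ of $M$, with $\|\Psi-\id\|_{C^2}<\epsilon$, that has the following property. For every $C^1$ map $f$ satisfying $|Df\,v|\ge\lambda_0|v|$ for all $v\in TM$, the map $\Psi\circ f$ is almost surely regular.
\end{thm}

So the residual set of theorem~\ref{t.main} is negligible in a probabilistic sense.

Our criterion for type III adapts the first return criterion of~\cite{AB1}, and perturbations supported on a tower are used in both~\cite{AB1} and~\cite{AB2}. Lemma~\ref{l.tree} below is a second moment computation of the kind used for multiplicative cascades~\cite{KP}. Square summability conditions for eigenfunctions of transfer operators have appeared for special classes of potentials in~\cite{CDLS,EFMV}.

\section{Some preliminaries}

\subsection{Notation}

An expanding map expands in one step for a suitable smooth metric, and theorem~\ref{t.main} does not depend on the metric. So we fix a metric, numbers $1<\lambda<\Lambda$, and a modulus $\omega$, scaled so that $\omega(t)\ge t$ for $t\le\operatorname{diam}M$. We work in the set
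$$
\cB=\bigl\{f;\ \lambda^2|v|\le|Df\,v|\le\tfrac12\Lambda|v|\text{ for all }v\in TM,\ \ [Df]_\omega\le\Lambda\bigr\}.
$$
Positive constants $C$ and $c$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $M$, $\lambda$ and $\Lambda$. The symbol $o(\cdot)$ and the word ``large'' are uniform over $\cB$ but may also depend on $\omega$.

Integrals and $L^p$ norms refer to $m$ unless stated otherwise. With $Jf=|\det Df|$, the transfer operator is
$$
L_fF(x)=\sum_{f(y)=x}F(y)/Jf(y).
$$
It is a contraction of $L^1$, and $f\mapsto L_f$ is strongly continuous on $\cE^1$. For a diffeomorphism $S$ we write $S^*F=(F\circ S)\,JS=L_{S^{-1}}F$.

Let $f\in\cB$, and suppose $\|\Psi-\id\|_{C^1}\le\alpha$ and $\|\Psi-\id\|_{C^2}\le\beta$. By the chain rule, $\|\Psi\circ f-f\|_{C^1}\le C\alpha$, and the variation of $D(\Psi\circ f-f)$ over a distance $t$ is at most
\begin{equation}\label{e.comp}
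C\min(\alpha,\beta t)+C\alpha\,\omega(t).
\end{equation}

\subsection{Distortion and recurrence}

Consider maps that expand by at least $\lambda$ and whose log-Jacobians have modulus $C\omega$. Let $P$ be a product of $t$ transfer operators of such maps. Lifting a geodesic from $x$ to $x'$ pairs the preimages of these two points. Paired preimages are within $\lambda^{-t}\dist(x,x')$ of each other, and their weights have ratio at most
\begin{equation}\label{e.pair}
\exp\Bigl(C\sum_{i=1}^t\omega\bigl(\lambda^{-i}\dist(x,x')\bigr)\Bigr)\le D_t,\qquad D_t=e^{o(t)}.
\end{equation}
Since $\int P1=1$, it follows that for Lipschitz $F\ge0$,
\begin{equation}\label{e.dist}
D_t^{-1}\le P1\le D_t,\qquad PF(x)\le D_t\,PF(x')+CD_t^2\lambda^{-t}\Lip F.
\end{equation}
These bounds pass to averages of such products.

\begin{lemma}\label{l.rec}
Let $f\in\cB$ and $p\ge1$. Distinct points with the same image under $f^p$ are at least $c\Lambda^{-p}$ apart. Moreover, $m\{x;\ \dist(f^px,x)\le t\}\le C\Lambda^{dp}t$ for all $t>0$.
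\end{lemma}

\begin{proof}
If $\dist(x,y)\le c\Lambda^{-p}$, the image under $f^p$ of the geodesic from $x$ to $y$ lies in a convex ball. So it is homotopic to the geodesic between its endpoints, and lifting the latter gives $\dist(f^px,f^py)\ge\lambda\dist(x,y)$. This proves the first claim. It also shows that the set in the second claim meets each ball of radius $c\Lambda^{-p}/2$ in a set of diameter at most $Ct$.
\end{proof}

\subsection{Vector fields}

Let $\mathbb D$ be the unit ball of $\R^d$. We use two known facts.
\begin{itemize}
\item (Bogovski\u\i~\cite{Bo}.) If $F\in L^2(\mathbb D)$ has mean zero, then $F=\dv Y$ for some $Y\in W_0^{1,2}(\mathbb D,\R^d)$ with $\|DY\|_2\le C\|F\|_2$.
\item (Lipschitz truncation~\cite{AF,DMS}.) For $Y\in W^{1,2}_0(\mathbb D,\R^d)$ and $t>0$ there is a Lipschitz field $X$, vanishing on $\partial\mathbb D$, with $\|DX\|_\infty\le Ct$ and $|\{X\ne Y\}|\le Ct^{-2}\|DY\|_2^2$.
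\end{itemize}

\begin{lemma}\label{l.field}
For every $c_0>0$ there are $c_1,C_1>0$ with the following property. Let $w:\mathbb D\to[0,1]$ be $\ell$-Lipschitz, $\ell\ge1$, with variance at least $c_0$. Then some $X\in C_c^\infty(\mathbb D,\R^d)$ satisfies
$$
\|DX\|_\infty<1,\qquad\|D^2X\|_\infty<C_1\ell,\qquad\int_{\mathbb D}w\dv X>c_1.
$$
\end{lemma}

\begin{proof}
Solve $\dv Y=w-\bar w$, where $\bar w$ is the mean of $w$, and truncate $Y$ at level $t$. With $E=\{X\neq Y\}$ we have
$$
\Bigl|\int w\dv(X-Y)\Bigr|\le C(t|E|+|E|^{1/2})\le C/t.
$$
Fix a large $t$ and divide $X$ by a constant. This gives $\|DX\|_\infty\le1/2$ and $\int w\dv X\ge2c_1$. Extend $X$ by zero, conjugate it by the homothety of ratio $1-2\theta$, and mollify at scale $\theta$. Transferring these operations to $w$ shows that the integral changes by $O(\ell\theta)$. Take for $\theta$ a small multiple of $1/\ell$.
\end{proof}

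\section{Plan of proof}

For $f\in\cE^1$ and a ball $U$, let
$$
P_UF=\sum_{t\ge0}1_UL_f(1_{U^c}L_f)^t(1_UF)
$$
be the transfer operator of the first return map to $U$. It is a positive contraction of $L^1(U)$. Put $\chi(t)=\min(t,2)-\min(t,1)$ and
$$
\Delta(f,U)=\sup_{N\ge1}\int_U\chi(\bar P_N1),\qquad\text{where }\bar P_N=\frac1N\sum_{j=1}^NP_U^j.
$$

\begin{defn}
Let $\kappa>0$. A map $f$ is \emph{$\kappa$-good} on a ball $B$ if there are finitely many disjoint balls $U_i\subset B$ with $\sum_i\Delta(f,U_i)>\kappa\,m(B)$.
\end{defn}

A ball is \emph{rational} if its radius is rational and its center lies in a fixed countable dense set. Theorem~\ref{t.main} rests on four propositions.

\begin{prop}\label{p.crit}
If for some $\kappa>0$ the map $f\in\cE^1$ is $\kappa$-good on every rational ball, then $f$ has no aci$\sigma$.
\end{prop}

\begin{prop}\label{p.open}
Being $\kappa$-good on a given ball is an open condition in $\cE^1$.
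\end{prop}

\begin{prop}\label{p.dense}
There is $\kappa>0$, depending only on $M$, $\lambda$ and $\Lambda$, with the following property. Assume \eqref{e.div}, let $f$ lie in the interior of $\cB$ in $\cE^{1,\omega}$, and let $B$ be a ball. Then $f$ can be approximated in $\cE^{1,\omega}$ by regular maps that are $\kappa$-good on $B$. If $f$ is smooth, they can be taken in $\cE_0^{1,\omega}$.
\end{prop}

\begin{prop}\label{p.acip}
If \eqref{e.div} fails, every $f\in\cE^{1,\omega}$ has an acip.
\end{prop}

\begin{proof}[Proof of theorem~\ref{t.main}]
Assume \eqref{e.div}. Every point of $\cE^{1,\omega}$ or $\cE^{1,\omega}_0$ has a neighborhood $\cU$ contained in the interior of some $\cB$. By propositions~\ref{p.open} and~\ref{p.dense}, the maps that are $\kappa$-good on a given rational ball are open and dense in $\cU$.

The same holds for small open sets $\cU\subset\cE^1$. Indeed, we can fix the metric, $\lambda$ and $\Lambda$ on $\cU$, and choose for each $f\in\cU$ a modulus that satisfies \eqref{e.div} and $[Df]_\omega<\Lambda$. The number $\kappa$ does not depend on this choice.

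By proposition~\ref{p.crit}, the set of maps with an aci$\sigma$ is locally meager in each of the three spaces. By the Banach category theorem it is meager.

A map is exact if $\inf_N\|L_f^NF\|_1=0$ for a countable dense set of mean zero $F\in L^1$. It is conservative if $\sup_N\int\min(T,\sum_{t<N}L_f^t1)=T$ for all $T\in\N$. These are $G_\delta$ conditions, and they hold on the dense set of regular maps. The last assertion of the theorem is proposition~\ref{p.acip}.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p.crit}]
Let $\rho$ be the density of an aci$\sigma$. Iterating the identity $\rho=L_f(1_U\rho)+L_f(1_{U^c}\rho)$ gives $P_U\rho\le\rho$ for every $U$. Let $0<\epsilon<\kappa/3$. After scaling $\rho$, the set $Z=\{1\le\rho\le1+\epsilon\}$ has positive measure. So some rational ball $B$ satisfies $m(B\setminus Z)<\epsilon\,m(B)$. For any ball $U\subset B$ we have
$$
\bar P_N1\le1+\epsilon+\bar P_N1_{U\setminus Z}\quad\text{on }U\cap Z.
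$$
Hence $\Delta(f,U)\le\epsilon\,m(U)+2m(U\setminus Z)$. The sum over a disjoint family is at most $3\epsilon\,m(B)$, so $f$ is not $\kappa$-good on $B$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p.open}]
If the series defining $P_U$ is truncated, then $\int_U\chi(\bar P_N1)$ becomes continuous in $f$. By monotone convergence, $\Delta(\cdot,U)$ is a supremum of continuous functions.
\end{proof}

Section~\ref{s.random} proves theorem~\ref{t.random} in a quantitative form. Section~\ref{s.dense} proves proposition~\ref{p.dense}. The idea is that a perturbation of size $\tau$ along a tower of height $q$ changes the invariant density by about $\tau q$. Changes made at different scales are almost orthogonal, and \eqref{e.div} says that the sum of their squares diverges. Section~\ref{s.acip} proves proposition~\ref{p.acip}.

\section{Proof of theorem~\ref{t.random}}\label{s.random}

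\subsection{Step 1. Scales and noise}

Let $A=2d+6$ and $\sigma_k=\exp(-A^k)$. When a large index $k$ is understood, we write
$$
\sigma=\sigma_k,\qquad\delta=\sigma^{1/6},\qquad s=\delta^2,\qquad r=\sigma^{d+3},\qquad\sigma'=\sigma_{k+1}=r^2.
$$
Let $n=n_k$ be the largest integer with $\Lambda^{100dn}\le\delta^{-1}$, so that $n_{k+1}/n_k\to A$. Let
$$
q=q_k=\bigl\lfloor(\omega(\sigma)+1/n)^{-1}\bigr\rfloor.
$$
Then $q\le n$, $q\,\omega(\sigma)\le1$, and $q_k$ is nondecreasing and tends to infinity.

Using bump functions, choose finitely many smooth vector fields $Z_\alpha$ as follows. Their supports have diameter at most $s$, and each ball of radius $s$ meets at most $C$ of the supports. Moreover $\|Z_\alpha\|_{C^i}\le Cs^{-i}$ for $i\le2$, and $\sum_\alpha\langle Z_\alpha,v\rangle^2\ge|v|^2$ on $TM$. The \emph{noise} $\zeta=(\zeta_\alpha)$ is a family of independent variables with a fixed smooth density supported in $[-1,1]$. Noises of different indices $k$ are independent. Define
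$$
S(x)=S_k(x)=\exp_x\Bigl(\sigma\sum_\alpha\zeta_\alpha Z_\alpha(x)\Bigr),\qquad K=K_k=\E\,S^*.
$$
Then $S$ is a smooth diffeomorphism whose law depends only on $M$ and $k$, and
\begin{equation}\label{e.S}
\|S^{\pm1}-\id\|_{C^i}\le C\sigma^{1-i/3}\qquad(i=0,1,2).
\end{equation}
In particular $\Lip(K1)\le1$.

The operator $K$ has a kernel $K(x,y)$ that vanishes for $\dist(x,y)>C\sigma$ and is $C\sigma^{-d-1}$-Lipschitz in each variable. To see this, note that on any ball of radius $cs$ some $d$ of the fields form a uniformly nondegenerate frame. Freeze the other $\zeta_\alpha$, and change variables from the remaining $d$ to $y=S(x)$. These $d$ variables become functions of $(x,y)$ with derivatives $O(1/\sigma)$. The Jacobian of the change is $O(\sigma^{-d})$, with derivatives $O(\sigma^{-d}/s)$.

\subsection{Step 2. The averaged operator}

For $f\in\cB$ let $\cL=KL_f$. Its powers are averages of products of transfer operators of maps $S^{-1}\circ f$.

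\begin{lemma}\label{l.avg}
For large $k$, the operator $\cL$ fixes a unique probability density $\pi=\pi_k(f)$, and:
\begin{enumerate}
\item[(a)] $e^{-o(n)}\le\pi\le e^{o(n)}$, and $\cL^t1\le e^{o(n)}$ for all $t\ge0$.
\item[(b)] There is an integer $H=e^{o(n)}$ such that $\|\cL^HF\|_1\le\frac12\|F\|_1$ whenever $\int F=0$. Hence $\|\rho-\pi\|_1\le2H\|\cL\rho-\rho\|_1$ whenever $\int\rho=1$.
\item[(c)] $\Lip(\log\pi)\le1/\sigma$, and $S^*L_f\pi=(1+O(1/q))\pi$ for every value of $\zeta$, including $\zeta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F$ is a probability density, then $\Lip(\cL F)\le C\sigma^{-d-1}$. Take $T\asymp n$ with $\lambda^{-T}\le\sigma^{d+2}$. The function $\cL^{T+1}F$ takes the value $1$ somewhere, so \eqref{e.dist} gives
$$
(2D_T)^{-1}\le\cL^{T+1}F\le2D_T.
$$
Thus $\cL^{T+1}$ contracts mean zero functions in $L^1$ by the factor $1-(2D_T)^{-1}$. This gives the existence and uniqueness of $\pi$, as well as (a) and (b). Also $\cL^t1\to\pi$ uniformly.

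For $F>0$ let $b(F)=\sup\{\log F(x)-\log F(x');\ \dist(x,x')\le\sigma\}$. If $b(F)\le2$, the formula
$$
\nabla KF(x)=\int\nabla_xK(x,y)\bigl(F(y)-F(x)\bigr)\,dm(y)+F(x)\nabla K1(x)
$$
gives $\Lip(\log KF)\le C(b(F)/\sigma+1)$. By \eqref{e.pair},
$$
b(L_fF)\le b(F)+C\omega(\sigma),\qquad b(\cL^\ell G)\le\lambda^{-\ell}\sigma\Lip(\log G)+C\ell\,\omega(\sigma).
$$
Take $G=\cL F$ and a large constant $\ell$. We obtain $b(\cL^{\ell+1}F)\le\frac12b(F)+C\omega(\sigma)$ whenever $b(F)\le1$. Iterating from $F=1$ gives $b(\pi)\le C\omega(\sigma)$, and then $b(L_f\pi)\le C\omega(\sigma)$.

Since $\pi=KL_f\pi$, the first claim of (c) follows. By \eqref{e.S} we also have $S^*L_f\pi=(1+O(1/q))L_f\pi$. Averaging gives $\pi=(1+O(1/q))L_f\pi$, and the second claim follows.
\end{proof}

\subsection{Step 3. Orthogonality on the tree of preimages}

The \emph{noise near $y$} consists of those $\zeta_\alpha$ for which the support of $Z_\alpha$ meets $B(y,s)$. Points at least $3s$ apart share no such variable. Write $B_y=B(y,\delta^3)$. Let $f\in\cB$, and suppose we are given the following objects.
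\begin{itemize}
\item A non-random operator $K'$ which is an average of operators $R^*$, where the $R$ are diffeomorphisms with $\|R-\id\|_{C^i}\le C(\sigma')^{1-i/3}$ for $i=0,1$. Note that
\begin{equation}\label{e.Kprime}
|K'F-F|\le C\sigma'\Lip F+C(\sigma')^{2/3}|F|.
\end{equation}
\item A diffeomorphism $\Phi$, measurable in $\zeta$, with $\dist(\Phi x,x)\le\sigma$ and $\|\Phi-\id\|_{C^1}\le C/q$. For every $y$, the restriction $\Phi|B_y$ is determined by the noise near $fy,\dots,f^ny$.
\item A continuous function $G$, measurable in $\zeta$. For every $y$, the restriction $G|B_y$ is determined by the noise near the points of $f^{-1}y\cup\dots\cup f^{-n}y$.
\end{itemize}

\begin{lemma}\label{l.tree}
Let $P=K'\Phi^*S^*L_f$ and $\Gamma=K'\Phi^*(S^*-K)G$. For large $k$ and $0\le t\le n$,
$$
\E\|P^t\Gamma\|_2^2\le\lambda^{-t}\,\E\|\Gamma\|_2^2+\delta\sup_\zeta\|G\|_\infty^2.
$$
\end{lemma}

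\begin{proof}
Call $x$ \emph{separated} if distinct vertices of the tree $\bigsqcup_{0\le i\le3n}f^{-i}(f^nx)$ are at least $3s$ apart. By lemma~\ref{l.rec}, this always holds for vertices of equal depth. If it fails for two vertices of different depths, then $x'=f^nx$ satisfies $\dist(f^px',x')\le3s\Lambda^{3n}$ for some $1\le p\le3n$. By lemma~\ref{l.rec} and the bound $L_f1\le\Lambda^d$, the non-separated points have measure at most $C\Lambda^{7dn}s$. Since $|P^t\Gamma|\le C\Lambda^{dn}\|G\|_\infty$, they contribute at most the last term in the statement.

Let $x$ be separated. Following inverse branches, write
$$
P^tF(x)=\sum_{y\in f^{-t}x}\int F\,d\mu_y,
$$
where $\mu_y$ is a positive measure on $B(y,C\sigma)$ of mass at most $\lambda^{-t}$. Put $Y_y=\int\Gamma\,d\mu_y$. Then $Y_y=\int(S^*-K)G\,d\mu_y'$, where $\mu_y'$ is a measure on $B(y,C\sigma)$ determined by the noise near $fy,\dots,f^{t+n}y$.

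Condition on all the noise except that near $y$. Since $x$ is separated, this fixes $\mu'_y$, $G|B_y$, and every $Y_{y'}$ with $y'\ne y$. As $K=\E S^*$, the conditional mean of $Y_y$ is zero. So the $Y_y$ are orthogonal, and by Cauchy--Schwarz,
$$
\E\bigl(P^t\Gamma(x)\bigr)^2=\sum_y\E Y_y^2\le\lambda^{-t}\,\E P^t(\Gamma^2)(x).
$$
Now integrate in $x$, using that $P$ preserves integrals.
\end{proof}

\subsection{Step 4. Noise at all scales}

\begin{prop}\label{p.free}
Let $k$ be large, $f_k\in\cB$, and $f_{j+1}=S_j^{-1}\circ f_j$ for $j\ge k$. Assume that $f_j\in\cB$ for all $j$ and all values of the noise. Then $g=\lim f_j$ is almost surely regular, and
\begin{equation}\label{e.free}
\E\|h_g-\pi_j(f_j)\|_2^2\le Cq_j^{-2}\|\pi_k(f_k)\|_2^2\qquad(j\ge k).
\end{equation}
\end{prop}

\begin{proof}
The limit exists in $\cE^{1,\omega}$ by \eqref{e.comp} and \eqref{e.S}. Fix $j\ge k$, use the notation of index $j$, and condition on the noises of all other indices. Then $L_g=R^*S^*L_{f_j}$, where $R$ accounts for the indices above $j$. For non-random continuous $G$,
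\begin{equation}\label{e.split}
(L_g-\cL)G=R^*(S^*-K)L_{f_j}G+(R^*-I)\cL G.
\end{equation}
Since $\Lip(\cL G)\le C\|G\|_\infty/\sigma$, the last term is at most $\sigma\|G\|_\infty$ by \eqref{e.Kprime}. So lemma~\ref{l.tree}, with $K'=R^*$ and $\Phi=\id$, gives
$$
\E\|L_g^n(L_g-\cL)G\|_1\le C\lambda^{-n/2}\|G\|_\infty.
$$
For continuous $F$, apply this to each term of
$$
L_g^{n+t}F-L_g^n\cL^tF=\sum_{i<t}L_g^{t-1-i}L_g^n(L_g-\cL)\cL^iF.
$$
Let $\hat\pi_j=L_g^{n_j}\pi_j(f_j)$. Using parts (a) and (b) of lemma~\ref{l.avg}, we get
\begin{equation}\label{e.window}
\E\bigl\|L_g^NF-\hat\pi_j\textstyle\int F\bigr\|_1\le\lambda^{-n_j/5}\|F\|_\infty
\quad\text{if }\ \lambda^{n_j/(8A)}\le N\le\lambda^{n_j/4}.
\end{equation}

We now drop the conditioning. The time $N_j=\lfloor\lambda^{n_j/4}\rfloor$ is allowed in \eqref{e.window} for both $j$ and $j+1$. Hence $\E\|\hat\pi_{j+1}-\hat\pi_j\|_1\le2\lambda^{-n_j/5}$. On the other hand $e^{-o(n_j)}\le\hat\pi_j\le e^{o(n_j)}$, by \eqref{e.dist} and lemma~\ref{l.avg}. The upper bound shows that $\hat\pi_j$ converges in $L^p(\PP\times m)$ for every $p<\infty$, and that its limit $h$ satisfies
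\begin{equation}\label{e.limit}
\E\|h-\hat\pi_j\|_2^2\le\lambda^{-n_j/6}.
\end{equation}
The lower bound and \eqref{e.limit} show that $h>0$ a.e.

By Borel--Cantelli, almost surely $L_g^{N_j}F\to h\int F$ in $L^1$ for a countable dense set of $F$, and hence for all $F\in L^1$. Taking $F=1$ and $F=L_g1$ gives $L_gh=h$. So $\|L_g^NF-h\int F\|_1$ is nonincreasing in $N$, and $g$ is regular.

Finally, with $\pi=\pi_j(f_j)$ we have $\hat\pi_j-\pi=\sum_{t<n}L_g^t(L_g-\cL)\pi$. By lemma~\ref{l.avg}(c), $|(S^*-K)L_{f_j}\pi|\le C\pi/q$. So \eqref{e.split}, lemma~\ref{l.tree} and \eqref{e.limit} give
$$
\E\|h-\pi_j(f_j)\|_2^2\le Cq_j^{-2}\,\E\|\pi_j(f_j)\|_2^2.
$$
Errors that are exponentially small in $n$ have been absorbed, using $q\le n$ and $\|\pi\|_2\ge1$. Since $q_j$ is large, this inequality for $j$ and for $k$ gives $\E\|\pi_j(f_j)\|_2^2\le4\,\E\|h\|_2^2\le C\|\pi_k(f_k)\|_2^2$. This proves \eqref{e.free}.
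\end{proof}

\begin{proof}[Proof of theorem~\ref{t.random}]
Let $\Psi=\lim_j S_j^{-1}\circ\dots\circ S_{k_0}^{-1}$, with $k_0$ large in terms of $M$, $\lambda_0$ and $\epsilon$. The limit exists in $C^2$ by \eqref{e.S}. Given $f$, take $\lambda=\lambda_0^{1/3}$, and choose $\omega$ and $\Lambda$ so that all the maps $S_j^{-1}\circ\dots\circ S_{k_0}^{-1}\circ f$ lie in $\cB$. Apply proposition~\ref{p.free} at a large index, conditionally on the earlier noises.
\end{proof}

\section{Proof of proposition~\ref{p.dense}}\label{s.dense}

Steps 1 to 4 prove the following statement about a single scale. Steps 5 to 7 iterate it.

\begin{prop}\label{p.tower}
Let $f\in\cB$, let $k$ be large, and let $0<\tau\le\omega(\sigma')$. Put $\pi=\pi_k(f)$ and $a=\tau q\le1$. There are a value of $S$ and a smooth diffeomorphism $\Phi$, with
\begin{equation}\label{e.Phi}
\|\Phi^{-1}-\id\|_{C^1}\le C\tau,\qquad\|\Phi^{-1}-\id\|_{C^2}\le\tau\sigma/\sigma',
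\end{equation}
such that $g=\Phi^{-1}\circ S^{-1}\circ f$ satisfies $\pi_{k+1}(g)=\pi+u+\xi$, where
$$
|u|\le Ca\pi,\qquad\|u\|_1\ge ca,\qquad\|\xi\|_2\le Cq^{-1/2}\|\pi\|_2,
$$
and $|\int uF|\le\sigma^3\Lip F$ for every Lipschitz function $F$.
\end{prop}

By \eqref{e.comp} and the concavity of $\omega$, any such $g$ lies in a fixed class like $\cB$, with weaker constants. So lemma~\ref{l.avg} applies to it.

\subsection{Step 1. A tower}

We claim that there is a set $W$, with $s$-neighborhood $W_0$, such that the sets $W_j=f^{-j}W_0$, $0\le j\le q$, are disjoint and
\begin{equation}\label{e.tower}
\int_{f^{-j}W}\pi\ge\frac cq\quad(0\le j\le q),\qquad\int_{W_0}\pi^2\le\frac Cq\|\pi\|_2^2.
\end{equation}

Take a maximal $\delta$-separated set, and mark each of its points independently with probability $\theta$, a small multiple of $1/q$. Let $W$ consist of the points $x$ within $\delta$ of a mark such that $fx,\dots,f^qx$ are at distance at least $4\delta$ from all marks. Since $\Lambda^qs<\delta$, the $W_j$ are disjoint. By lemma~\ref{l.avg}(c),
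$$
\int_{f^{-j}W}\pi=\int_WL_f^j\pi\asymp\int_W\pi\qquad(0\le j\le q).
$$
In particular $\int_W\pi\le C/q$.

Every point lies in $W_0$ with probability at most $C\theta$. If $\dist(f^jx,x)>5\delta$ for $1\le j\le q$, then $x\in W$ with probability at least $\theta(1-Cq\theta)\ge\theta/2$. By lemmas~\ref{l.rec} and~\ref{l.avg}(a), such points carry at least half the mass of $\pi$. Taking expectations, we find a marking with
$$
\int_W\pi-c\,\|\pi\|_2^{-2}\int_{W_0}\pi^2\ge\theta/8.
$$
This implies \eqref{e.tower}. From now on $W$ is fixed.

Fix a finite atlas of volume preserving charts. A \emph{cell} is a ball of radius $C_0r$ in one of these charts. The constant $C_0$ is so large that a cell contains the $6r$-neighborhood of the concentric ball of half the radius. For $0\le j<q$, take a maximal $Cr$-separated subset of $f^{-j}W$, and center a cell at each of its points. These are the \emph{cells of level $j$}. For a suitable $C$ they are disjoint, and they lie in $W_j$. Since $\Lip(\log\pi)\le1/\sigma$, their union $V_j$ satisfies
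\begin{equation}\label{e.level}
\int_{V_j}\pi\ge c/q.
\end{equation}

\subsection{Step 2. The perturbation}

Let $\mathcal N$ be a maximal $4r$-separated subset of $M$, and let $w=\min(1,\dist(\cdot,\mathcal N)/r)$. Every ball of radius $6r$ contains a ball of radius $r/4$ on which $w\le1/4$, and one on which $w\ge3/4$.

For each value of $\zeta$ we define $\Phi$ to be the identity outside the cells, and we define it on the cells by induction on the level. Let $Q$ be a cell of level $j$. The map $g=\Phi^{-1}\circ S^{-1}\circ f$ will be $C\sigma$-close to $f$, so $g^iQ\subset W_{j-i}$ for $i\le j$. Hence $w_j=w\circ g^j$ is already defined on $Q$, since there it involves only the lower levels.

We check that $w_j$ has variance at least $c$ on $Q$. The sets $g^iQ$, $i\le j$, have diameter less than $\sigma$. So $g^j|Q$ is injective, and its Jacobian varies by a factor at most $\exp(Cq\,\omega(\sigma))\le C$. Let $Q'\subset Q$ be the ball of half the radius. Since inverse branches contract, $g^jQ$ contains the $6r$-neighborhood of $g^jQ'$. Consider the $6r$-balls centered on a maximal $12r$-separated subset of $g^jQ'$. They show that each of $\{w\le1/4\}$ and $\{w\ge3/4\}$ meets $g^jQ$ in measure at least $c\,m(g^jQ')$. Pulling back gives the claim.

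After rescaling $Q$ to the unit ball, $w_j$ is $C\Lambda^n$-Lipschitz. So lemma~\ref{l.field} gives a smooth field $X$, compactly supported in $Q$, with
$$
\|DX\|_\infty<1,\qquad\|D^2X\|_\infty<C\Lambda^n/r,\qquad\int_Qw_j\dv X>c\,m(Q).
$$
We take the first such field in a fixed $C^2$-dense sequence, so that $X$ is a measurable function of $w_j|Q$. In the chart of $Q$, put $\Phi=\id+\tau X$. This completes the induction. The bounds \eqref{e.Phi} hold because $C\Lambda^n/r\le\sigma/\sigma'$.

We record how $\Phi$ depends on the noise.
\begin{itemize}
\item[($*$)] If $B_y$ meets a cell of level $j$, then $B_{f^iy}\subset W_{j-i}$ for $0\le i\le j$, and $\Phi|B_y$ is determined by the noise near $fy,\dots,f^jy$.
\end{itemize}
The inclusions follow from $\Lambda^n\delta^3=o(s)$. For the second claim, unwind the induction. It uses $S$ only at the points of index $1,\dots,j$ of $C\sigma$-pseudo-orbits of $f$ that start in a cell meeting $B_y$. These points lie within $C\Lambda^n\delta^3<s$ of $fy,\dots,f^jy$.

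\subsection{Step 3. The main term}

The estimates in this step hold for every value of $\zeta$. Let $K'=K_{k+1}$ and $P=K'L_g=K'\Phi^*S^*L_f$. Put $\eta=\Phi^*\pi-\pi$ and $\eta_j=1_{V_j}\eta$, and define
$$
u_i=\sum_{i\le j<q}P^{j-i}\eta_j,\qquad u=\sum_{0\le i<q}u_i.
$$
The function $u_i$ vanishes outside $W_i$, and
\begin{equation}\label{e.tele}
Pu-u=Pu_0-\eta.
\end{equation}
On a cell, $\Phi$ moves points by at most $C\tau r$. So by lemma~\ref{l.avg}(c),
\begin{equation}\label{e.eta}
\eta=\tau\pi\,\bigl(\dv X+O(\tau+r/\sigma)\bigr).
\end{equation}
In particular $|\eta|\le C\tau\pi$. Together with lemma~\ref{l.avg}(c) and $\tau\le1/q$, this gives $P\pi\le(1+C/q)\pi$. Therefore
$$
\sum_i|u_i|\le\sum_{t<q}P^t|\eta|\le Ca\pi.
$$

Next, $|\int\eta_jF|=|\int_{V_j}\pi\,(F\circ\Phi^{-1}-F)|\le Cr\Lip F$. The adjoint $P^*$ multiplies Lipschitz constants by at most $\Lambda$. Hence
\begin{equation}\label{e.weak}
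\sum_i\Bigl|\int u_iF\Bigr|\le Cq^2\Lambda^qr\Lip F\le\sigma^{d+2}\Lip F.
\end{equation}

It remains to bound $\|u\|_1$ from below. On each cell, $\pi$ is constant up to a factor $1+o(1)$. So \eqref{e.eta} and the choice of $X$ give $\int w_j\eta_j\ge c\tau\int_{V_j}\pi$. The diffeomorphisms averaged in $K'$ move points by at most $C\sigma'$, so
$$
|(P^*)^{j-i}w_i-w_j|\le C\Lambda^n\sigma'/r=o(1).
$$
Since $\|\eta_j\|_1\le C\tau\int_{V_j}\pi$, we deduce from \eqref{e.level} that $\int w_i\,P^{j-i}\eta_j\ge c\tau/q$. As the $W_i$ are disjoint,
$$
\|u\|_1=\sum_i\|u_i\|_1\ge\sum_i\int w_iu_i\ge c\tau q=ca.
$$

\subsection{Step 4. The remainder}

Let $G=L_f(\pi+u_0)$ and $\Gamma=K'\Phi^*(S^*-K)G$. We first check that lemma~\ref{l.tree} applies. The condition on $\Phi$ follows from ($*$). The function $L_fP^j\eta_j$ on $B_y$ is a sum over chains of $f$-preimages $y_j\mapsto\dots\mapsto y_0\mapsto y$. A chain contributes only if $B_{y_j}$ meets a cell of level $j$. In that case $B_{y_i}$ meets only cells of level $i$, so by ($*$) the contribution is determined by the noise near $y_0,\dots,y_j$. Since $j<n$, this is the condition on $G$.

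By \eqref{e.tele} and $KL_f\pi=\pi$,
$$
P(\pi+u)-(\pi+u)=\Gamma+(K'-I)\Phi^*\pi+K'\Phi^*KL_fu_0.
$$
The second term on the right is $O(\sigma)$ by \eqref{e.Kprime}, because $\Lip(\Phi^*\pi)\le e^{o(n)}\Lambda^n/r$. The third is $O(\sigma)$ by \eqref{e.weak}, applied to the functions $F=K(x,f(\cdot))$. So the function
$$
\rho=\pi+u+\sum_{t<n}P^t\Gamma
$$
satisfies $P\rho-\rho=P^n\Gamma+O(\sigma)$. Also $\int\rho=1$, and $|\rho|\le e^{o(n)}$ by \eqref{e.dist}.

Now $P$ is the averaged operator of $g$ at index $k+1$. By parts (a) and (b) of lemma~\ref{l.avg} at that index, and by lemma~\ref{l.tree},
$$
\E\|\pi_{k+1}(g)-\rho\|_2^2\le e^{o(n)}\,\E\|P\rho-\rho\|_1\le\lambda^{-n/3}.
$$
By lemma~\ref{l.avg}(c) and \eqref{e.tower},
$$
\|\Gamma\|_2\le Cq^{-1}\|\pi\|_2+C\|u_0\|_2\le Cq^{-1/2}\|\pi\|_2.
$$
We sum the bounds of lemma~\ref{l.tree} over $t<n$, using the triangle inequality in $L^2(\PP\times m)$. It follows that $\xi=\pi_{k+1}(g)-\pi-u$ satisfies $\E\|\xi\|_2^2\le Cq^{-1}\|\pi\|_2^2$. Some value of $\zeta$ satisfies the same bound. This proves proposition~\ref{p.tower}.

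\subsection{Step 5. Choice of the scales}

This is the only place where \eqref{e.div} is used.

\begin{lemma}\label{l.scales}
Let $\alpha_k=q_k\,\omega(\sigma_{k+1})\le1$. There is a set $I$ of indices such that
$$
\sum_{k\in I}\alpha_k^2=\infty,\qquad\sum_{k\in I}q_k^{-1/2}<\infty,
$$
and $\omega(\sigma_{k'+1})\le\frac12\omega(\sigma_{k+1})$ for all $k<k'$ in $I$.
\end{lemma}

\begin{proof}
If $\limsup\alpha_k>0$, a sparse enough subsequence will do. So assume $\alpha_k\to0$. Let $x_k=n_k\omega(\sigma_k)$. The integral in \eqref{e.div} equals $\int_0^\infty\omega(e^{-t})^2t\,dt$, so by monotonicity \eqref{e.div} means that $\sum x_k^2=\infty$. Since $\alpha_k\asymp x_{k+1}/(1+x_k)$, we have $x_k\to0$. Hence $q_k\asymp n_k$ and $\alpha_k\asymp x_{k+1}$ for large $k$.

Let $I$ be the set of large $k$ with $\omega(\sigma_{k+2})\le\frac12\omega(\sigma_{k+1})$. For large $k\notin I$ we have $x_{k+2}\ge2x_{k+1}$. So each maximal run of large indices outside $I$ is finite, and the sum of $x_{k+1}^2$ over the run is at most the term of the next index, which lies in $I$. Thus $\sum_{k\in I}x_{k+1}^2=\infty$.
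\end{proof}

Now let $f$ be as in proposition~\ref{p.dense}. Fix a small $\epsilon>0$, and then a large $k_0$. All maps below are obtained from $f$ by composing on the left, for $j=k_0,k_0+1,\dots$, with a value of $S_j^{-1}$. For finitely many $j\in I$, this is followed by a diffeomorphism $\Phi_j^{-1}$ satisfying \eqref{e.Phi} with $\tau=\epsilon\,\omega(\sigma_{j+1})$. By lemma~\ref{l.scales} and the concavity of $\omega$,
$$
\sum_{j\in I}\omega(\sigma_{j+1})\min\Bigl(1,\frac{\sigma_jt}{\sigma_{j+1}}\Bigr)
\le\sum_{j\in I,\ \sigma_{j+1}\le t}\omega(\sigma_{j+1})+\sum_j\sigma_j\,\omega(t)\le3\omega(t).
$$
By \eqref{e.comp}, \eqref{e.S} and induction, all these maps lie within $C\epsilon$ of $f$ in $\cE^{1,\omega}$, and hence in $\cB$. The sequences converge in $\cE^{1,\omega}$. If $f$ is smooth, their limits lie in $\cE_0^{1,\omega}$. It remains to find such a limit that is regular and $\kappa$-good on $B$.

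\subsection{Step 6. Adding up the scales}

We first use noise alone, starting from $f_{k_0}=f$. By proposition~\ref{p.free} and Borel--Cantelli, we can fix a realization $(f_k)$ whose limit $f_*$ is regular and satisfies
$$
\pi_k(f_k)\to h:=h_{f_*}\quad\text{in $L^2$, as $k\to\infty$ in $I$.}
$$

For each large $k\in I$ we build another limit $g_k$, starting from $f_k$. Take consecutive elements $k=k_1<\dots<k_p$ of $I$ such that the numbers $a_i=\epsilon\alpha_{k_i}$ satisfy $1\le\sum a_i^2\le2$. At each index $k_i$, apply proposition~\ref{p.tower}. At the indices between $k_i$ and $k_{i+1}$, and at all those after $k_p$, use noise alone, with values chosen by means of \eqref{e.free}. We obtain a regular map $g_k$ and probability densities
$$
\rho_1=\pi_k(f_k),\ \ \rho_2,\ \dots,\ \ \rho_{p+1}=h_k:=h_{g_k}.
$$
For $i\le p$, $\rho_i$ is the density $\pi$ in the $i$-th application of proposition~\ref{p.tower}. We now write $u_i$ for the function $u$ given by that application. Then
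$$
\rho_{i+1}=\rho_i+u_i+\xi_i,\qquad\|\xi_i\|_2\le Cq_{k_i}^{-1/2}\|\rho_i\|_2.
$$
Note that $g_k\to f_*$ in $C^1$ as $k\to\infty$.

\begin{lemma}\label{l.sum}
The $h_k$ are bounded in $L^2$, and $\int\chi(h_k/h)\,h\ge4\kappa$ for all sufficiently large $k\in I$. Here $\kappa>0$ depends only on $M$, $\lambda$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $0<\gamma<1$. Take a smooth positive probability density $\beta$ with $\int(h-\beta)^2/\beta\le\gamma^2$; for example, smooth $(h+t)/(1+t)$ for small $t>0$. Let $\nu=\beta m$, and write $\|\cdot\|$ for the norm of $L^2(\nu)$. Put $z_i=\rho_i/\beta$ and $v_i=u_i/\beta$. For $k$ large enough we have $\|z_1\|\le2$ and
$$
\|z_{i+1}-z_i-v_i\|\le e_i\|z_i\|,\qquad e_i=C_\beta\,q_{k_i}^{-1/2}.
$$
Only the constant $C_\beta\ge1$ depends on $\beta$, and $\sum_ie_i\to0$ as $k\to\infty$.

By lemma~\ref{l.avg}, $\Lip z_i\le\sigma_{k_i}^{-2}$ for $i\le p$. So for every $1$-Lipschitz function $F$ on $[0,\infty)$,
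\begin{equation}\label{e.mart}
\Bigl|\int F(z_i)\,v_i\,d\nu\Bigr|\le\sigma_{k_i}\le e_i.
\end{equation}
Taking $F(t)=t$, and using $|v_i|\le Ca_iz_i$ and $\|z_i\|\ge1$, we get
$$
\|z_{i+1}\|\le(1+Ca_i^2+2e_i)\|z_i\|.
$$
Hence $\|z_i\|\le C$ for all $i\le p+1$. This proves the first claim.

Let $\Theta(t)=-\log(1+t)$. Both $\Theta$ and $\Theta'$ are $1$-Lipschitz on $[0,\infty)$. Since $\epsilon$ is small, $|v_i|\le z_i/2$, and so
$$
\Theta(z_i+v_i)\ge\Theta(z_i)+\Theta'(z_i)v_i+\frac{v_i^2}{8(1+z_i)^2}.
$$
By Cauchy--Schwarz, the $\nu$-integral of the last term is at least $\|u_i\|_1^2/(8\|1+z_i\|^2)\ge ca_i^2$. Together with \eqref{e.mart}, this gives
$$
\int\Theta(z_{i+1})\,d\nu\ge\int\Theta(z_i)\,d\nu+ca_i^2-Ce_i.
$$
Summing over $i$, we get $\|h_k-\rho_1\|_1\ge c$. Hence $\int(h_k-h)^+\ge c$ for $k$ large enough.

The function $y=(h_k-h)^+/\beta$ thus satisfies $\int y\,d\nu\ge c$ and $\|y\|\le C$. By Cauchy--Schwarz again,
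$$
\int\min\bigl((h_k-h)^+,\beta\bigr)=\int\min(y,1)\,d\nu\ge\frac{(\int y\,d\nu)^2}{\int(y+y^2)\,d\nu}\ge c.
$$
This last constant $c$ does not depend on $\gamma$, and we call it $8\kappa$. Replacing $\beta$ by $h$ in the first integrand turns it into $\chi(h_k/h)h$, and changes the integral by at most $\|h-\beta\|_1\le\gamma$. Take $\gamma=4\kappa$.
\end{proof}

\subsection{Step 7. Localization}

We show that the deviation found in lemma~\ref{l.sum} is evenly spread over $M$. For $t\in\{1,2\}$, let $\psi_k=\min(h_k,th)$. Then
$$
L_{g_k}\psi_k\le\min(h_k,tL_{g_k}h)\le\psi_k+t\,|L_{g_k}h-h|.
$$
Since $L_{g_k}$ preserves integrals and $L_{g_k}h\to h$ in $L^1$, we get $\|L_{g_k}\psi_k-\psi_k\|_1\to0$. So every weak limit of $\psi_k$ in $L^2$ is fixed by $L_{f_*}$, and hence is a multiple of $h$. In the same way $h_k\to h$ weakly.

Along a subsequence, $\chi(h_k/h)h=\min(h_k,2h)-\min(h_k,h)$ therefore converges weakly to $\kappa'h$, for some $\kappa'\ge4\kappa$. Since $0\le\chi\le1$ and $h>0$ a.e., it follows that for every ball $U$,
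\begin{equation}\label{e.local}
\int_U\chi(h_k/h)\to\kappa'\,m(U).
\end{equation}

Write $\langle\cdot\rangle_U$ for the mean over $U$. The first return map of $g_k$ to $U$ preserves $h_km|_U$ and is ergodic. By the mean ergodic theorem, $\bar P_N1\to h_k/\langle h_k\rangle_U$ in $L^1(U)$. Thus
$$
\Delta(g_k,U)\ge\int_U\chi\bigl(h_k/\langle h_k\rangle_U\bigr).
$$
We have $\langle h_k\rangle_U\to\langle h\rangle_U$, and $|\chi(tz)-\chi(t)|\le\min(1,2|\log z|)$ for $t,z>0$. So by \eqref{e.local},
$$
\liminf_k\Delta(g_k,U)\ge4\kappa\,m(U)-\int_U\min\Bigl(1,2\Bigl|\log\frac{h}{\langle h\rangle_U}\Bigr|\Bigr).
$$
By the Lebesgue differentiation theorem, the last integral is at most $\kappa\,m(U)$ for all small balls around almost every point. By Vitali's theorem, finitely many disjoint such balls $U_i\subset B$ cover half the measure of $B$. Then $\liminf_k\sum_i\Delta(g_k,U_i)\ge\frac32\kappa\,m(B)$, so some $g_k$ is $\kappa$-good on $B$. Proposition~\ref{p.dense} is proved.

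\section{Proof of proposition~\ref{p.acip}}\label{s.acip}

Let $f\in\cE^{1,\omega}$ expand by at least $\lambda>1$, and assume that \eqref{e.div} fails. The notation of this section is independent of the previous two, and constants may depend on $f$ and $\omega$.

\subsection{Step 1. Coding}

We use a geometric coding tree, as in~\cite{P}. Let $D$ be the number of sheets of $f$, and join a point $x_*$ to its preimages by smooth paths $\gamma_1,\dots,\gamma_D$. Let $T$ be the shift on $\Sigma=\{1,\dots,D\}^{\N}$. Given $(i_0,i_1,\dots)\in\Sigma$, start at $x_*$ and follow successively the lifts of $\gamma_{i_p}$ under $f^p$, for $p=0,1,\dots$. The limit point defines a continuous map $\Pi:\Sigma\to M$ with $\Pi\circ T=f\circ\Pi$. It is onto, because the sets $f^{-p}x_*$ become dense. By uniqueness of lifts, it maps the $T$-preimages of each sequence bijectively onto the $f$-preimages of its image.

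Let $L$ be the transfer operator of $T$ with potential $\varphi=-\log Jf\circ\Pi$. Then $L(F\circ\Pi)=(L_fF)\circ\Pi$. So $L^*$ preserves the nonempty compact convex set of probabilities that project to $m$, and it has a fixed point $\nu$ there. It suffices to find a $T$-invariant probability that is absolutely continuous with respect to $\nu$, since its projection is an acip.

Let $\var_p$ be the largest oscillation of $\varphi$ on a cylinder of length $p$, so that $\var_p\le C\omega(\lambda^{-p})$. Put $p_k=32^k$ and $a_k=p_k\var_{p_k}$. Since \eqref{e.div} fails, $\sum a_k^2<\infty$.

\subsection{Step 2. Markov approximations}

Let $\varphi_k$ depend on the first $p_k$ symbols, with $|\varphi-\varphi_k|\le a_k/p_k$. Let $L_k$ be its transfer operator. Let $\cC_k$ be the cone of nonzero nonnegative functions of the first $p_k$ symbols. Let $D_k<\infty$ be the diameter of $L_k^{2p_k}\cC_k$ in the Hilbert metric $\operatorname{osc}\log(F/G)$.

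By Birkhoff's theorem~\cite{Bi}, the best Lipschitz constant of a positive matrix in this metric is $\tanh(\Delta/4)$, where $\Delta$ is the diameter of the image of the cone. Hence $L_k^{4p_k}\cC_k$ has diameter at most
$$
4\operatorname{artanh}\bigl(\tanh^2(D_k/4)\bigr)=2\log\cosh(D_k/2).
$$
We have $L_k^{2p_{k+1}}\cC_{k+1}\subset L_k^{4p_k}\cC_k$. Moreover, the weights of $L_k^{2p_{k+1}}$ and $L_{k+1}^{2p_{k+1}}$ agree up to a factor $e^{O(a_k)}$. Therefore
$$
D_{k+1}\le2\log\cosh(D_k/2)+Ca_k.
$$
The function $t-2\log\cosh(t/2)$ is positive and increasing for $t>0$, so $D_k\to0$. Then $D_{k+1}\le\frac12D_k+Ca_k$ for large $k$. So the sequence $\epsilon_k=a_k+D_k$ is square summable.

Let $h_k\in\cC_k$ be the Perron eigenfunction of $L_k$, normalized by $\nu(h_k)=1$, and let $\mu_k=h_k\nu$. The same comparison shows that $h_{k+1}$ is at Hilbert distance at most $D_k+Ca_k$ from $h_k$. Using also $L^*\nu=\nu$, we get
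\begin{equation}\label{e.hk}
h_{k+1}=e^{O(\epsilon_k)}h_k,\qquad Lh_k=e^{O(a_k/p_k)}h_k.
\end{equation}
In particular $L^th_k=(1+o(1))h_k$ for $t\le p_{k+1}$.

Now let $G\ge0$ be a nonzero function of the first $2p_k$ symbols, and let $3p_k\le t\le p_{k+1}$. Then $L_k^t(Gh_k)\in L_k^{2p_k}\cC_k$. So, uniformly in $G$ and $t$,
\begin{equation}\label{e.mix}
L^t(Gh_k)=(1+o(1))\,\mu_k(G)\,h_k\qquad(k\to\infty).
\end{equation}

\subsection{Step 3. Almost orthogonality}

\begin{lemma}\label{l.orth}
Let $d_k=h_{k+1}-h_k$. If $j\le k$ and $F$ depends on the first $p_j$ symbols, then
$$
|\nu(d_kF)|\le C\epsilon_k\,(3/4)^{(k-j)/2}\|F\|_\infty.
$$
\end{lemma}

\begin{proof}
Assume $\|F\|_\infty=1$. For $l\ge j$, let $F_l=p_l^{-1}\sum_{t<p_l}F\circ T^t$. This function depends on the first $2p_l$ symbols. Put $G_l=F_l-\mu_l(F_l)$ and $V_l=\mu_l(G_l^2)$. Up to a constant, $F_{l+1}$ is the mean of the functions $G_l\circ T^{ip_l}$, $0\le i<32$.

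Consider the scalar product in $L^2(\mu_l)$ of two of these functions, with indices $i$ and $i'$. It is at most $(1+o(1))V_l$, because $L^th_l=(1+o(1))h_l$. If $|i-i'|\ge3$ it is $o(1)V_l$, by \eqref{e.mix} applied to the positive and negative parts of $G_l$. Since $\mu_{l+1}\le(1+o(1))\mu_l$, we get $V_{l+1}\le(\frac5{32}+o(1))V_l$. As $V_l\le1$ for all $l$, it follows that $V_l\le C4^{-(l-j)}$.

Take $l=\lfloor(j+k)/2\rfloor$. By \eqref{e.hk},
$$
|\nu(d_kF)-\nu(d_kF_l)|\le p_l\,\nu(|Ld_k-d_k|)\le C\epsilon_k32^{l-k}.
$$
Also by \eqref{e.hk}, $|d_k|\le C\epsilon_k(3/2)^{k-l}h_l$. Since $\nu(d_k)=0$,
$$
|\nu(d_kF_l)|=|\nu(d_kG_l)|\le C\epsilon_k(3/2)^{k-l}\,2^{-(l-j)}.
$$
The lemma follows.
\end{proof}

\subsection{Step 4. Bounded entropy}

We have
$$
\nu(h_{k+1}\log h_{k+1})-\nu(h_k\log h_k)=\nu\Bigl(h_{k+1}\log\frac{h_{k+1}}{h_k}\Bigr)+\nu(d_k\log h_k).
$$
The first term on the right is at most $\nu(d_k^2/h_k)\le C\epsilon_k^2$. For the second, write $\log h_k=\log h_0+\sum_{j=1}^k\log(h_j/h_{j-1})$, and apply lemma~\ref{l.orth} to each summand. With $\epsilon_{-1}=1$, this gives
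$$
\sup_k\nu(h_k\log h_k)\le C+C\sum_k\epsilon_k^2+C\sum_{0\le j\le k}\epsilon_k\,\epsilon_{j-1}\,(3/4)^{(k-j)/2}<\infty.
$$
So the $h_k$ are uniformly integrable, and a subsequence converges weakly in $L^1(\nu)$ to a probability density $h$. By \eqref{e.hk}, $Lh=h$. Hence $h\nu$ is $T$-invariant, which proves proposition~\ref{p.acip}.

\end{document}
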